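\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bbr}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathbf X}
\newcommand{\pp}{\mathsf p}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\title[Strong planar Navier--Stokes--Fourier shocks]{Multi-dimensional stability of strong planar shock waves for the Navier--Stokes--Fourier system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider planar shock waves of the full compressible Navier--Stokes system for a heat-conducting ideal gas in two and three dimensions, with Stokes viscosity and Prandtl number $3/4$. We prove that every such shock with a sufficiently large compression ratio satisfies the uniform Evans condition. It is therefore nonlinearly stable in the whole space. The result covers all adiabatic exponents close to one and all large Mach numbers, with no upper bound on the Mach number or on the temperature ratio. The proof uses no numerical computation.
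\end{abstract}
\maketitle

\section{Introduction and Main results}

We consider the Navier--Stokes--Fourier system for an ideal gas
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho\mathbf u)=0,\\
&\partial_t(\rho\mathbf u)+\dv(\rho\mathbf u\otimes\mathbf u)+\nabla p=\dv\mathbb S,\\
&\partial_t(\rho H-p)+\dv(\rho H\mathbf u)=\dv(\mathbb S\mathbf u)+\tfrac43\mu\gamma\Delta e,
\end{aligned}\right.
\end{equation}
where $(x_1,x')\in\bbr^N$, $N=2,3$, $\gamma>1$, and
\[
p=(\gamma-1)\rho e,\qquad H=\gamma e+\tfrac12|\mathbf u|^2,\qquad
\mathbb S=\mu(\nabla\mathbf u+\nabla\mathbf u^T)-\tfrac23\mu(\dv\mathbf u)I .
\]
The viscosity $\mu>0$ is constant, and the heat conductivity corresponds to the Prandtl number $3/4$. For these coefficients the planar shock profiles were found by Becker \cite{Be}; see Gilbarg \cite{Gi} for general coefficients. We take the shock to be stationary, with the gas flowing from the state $\rho_-$ on the left to the state $\rho_+$ on the right. If $M>1$ is the upstream Mach number, then
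\begin{equation}\label{ratio}
\eps:=\frac{\rho_-}{\rho_+}=\frac{\gamma-1}{\gamma+1}+\frac{2}{(\gamma+1)M^2}.
\end{equation}

For scalar laws, the multi-dimensional stability of planar viscous shocks is well understood. Goodman \cite{Go} treated weak shocks and Hoff--Zumbrun \cite{HoZ} large ones, and Kang--Vasseur--Wang \cite{KVW} obtained an $L^2$-contraction up to a shift for shocks of any strength. The corresponding question for gas dynamics is whether large planar shocks are stable. Without viscosity, Erpenbeck \cite{Er} and Majda \cite{Ma} showed that all ideal-gas shocks are uniformly stable. With viscosity, Zumbrun--Serre \cite{ZS}, Zumbrun \cite{Z} and Nguyen \cite{Ng} reduced the question to a spectral condition, the uniform Evans condition.

Verifying that condition has remained the difficulty. For weak shocks, Freist\"uhler--Szmolyan \cite{FS} verified it with artificial viscosity, and Wang--Wang \cite{WW} proved nonlinear stability for the barotropic system on $\bbr\times\mathbb T^2$; see also Huang--Xu \cite{HX} for heat-conducting flow in $\bbr^3$. For strong shocks the known proofs are one-dimensional. We refer to Humpherys--Lafitte--Zumbrun \cite{HLaZ} and Vasseur--Yao \cite{VY} for the barotropic system, and to the recent work of Humpherys \cite{Hu}, building on \cite{HLZ1}, for the full system. In several dimensions, Humpherys--Lyng--Zumbrun \cite{HLZ2} gave numerical evidence of stability for monatomic and diatomic gases, and left a rigorous proof as an open problem. To our knowledge, no strong shock of the full system has been proved to be stable in several dimensions.

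Our first result is the following.

\begin{theorem}\label{thm:spectral}
There exists $\eps_0>0$ such that every planar shock of \eqref{NSF} with $\rho_-/\rho_+<\eps_0$ has the following properties. The linearized equations have no nontrivial solution $e^{\la t+i\eta\cdot x'}\Phi(x_1)$ with $\Phi\in L^2(\bbr)$, $\eta\in\bbr^{N-1}$, $\re\la\ge0$ and $(\la,\eta)\ne(0,0)$. Moreover, the uniform Evans condition holds.
\end{theorem}

\begin{remark}
1. By \eqref{ratio}, the theorem applies whenever $\gamma-1<\eps_0$ and $M^2>2/\eps_0$. It includes the limit $M\to\infty$ at fixed $\gamma$, in which the temperature ratio across the shock is unbounded.\\
2. We do not settle the whole problem of \cite{HLZ2}. A large compression ratio forces $\gamma$ to be close to one, and $\eps_0$ is not explicit. The values $\gamma=5/3$ and $7/5$, intermediate amplitudes, and other Prandtl numbers are not treated.
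\end{remark}

Our second result is on the nonlinear problem.

\begin{theorem}\label{thm:nonlinear}
Let $\bar{\mathcal U}(x_1)$ be a shock as in Theorem \ref{thm:spectral}, written in the conserved variables, and let $n\ge5$ be an integer. There exist $\delta_0,C>0$ such that, if $E_0:=\|\mathcal U_0-\bar{\mathcal U}\|_{L^1\cap H^n(\bbr^N)}\le\delta_0$, then \eqref{NSF} has a global solution $\mathcal U$ with data $\mathcal U_0$, and for $2\le r\le\infty$,
\[
\|\mathcal U(t)-\bar{\mathcal U}\|_{L^r}\le CE_0(1+t)^{-\frac{N-1}2(1-\frac1r)},\qquad
\|\mathcal U(t)-\bar{\mathcal U}\|_{H^n}\le CE_0(1+t)^{-\frac{N-1}4}.
\]
\end{theorem}

As $\eps\to0$, the shock becomes a pressureless flow striking a wall of heavy gas, as in the one-dimensional analysis of \cite{HLaZ}. In several dimensions this wall carries surface waves with $\la\approx\pm i\sqrt\eps|\eta|$, which are undamped to leading order. Stability depends on the sign of a small damping, produced by a shear layer in the heavy gas. For long waves there is a second difficulty: the surface waves travel at the downstream sound speed, so that they are glancing, and heat conduction enters at the same order as the damping. From \cite{HLaZ} we take the idea of matching across the thin layer, and from \cite{HLZ2} the use of the mass coordinate. Lemma \ref{lem:star} is a variant of the conjugation lemma of \cite{MZ}.

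Section 2 sets up the eigenvalue problem, and Section 3 excludes high frequencies. Section 4 studies the pressureless flow. Section 5 reduces the remaining frequencies to three algebraic relations, and Section 6 shows that they have no solution. One estimate is postponed to the Appendix.

\section{Preliminaries}

Throughout, $\eps$ is small, $R=1/\eps$ and $\ell=\ln R$. Constants $C$ are independent of $\eps$, $\gamma$ and the frequencies, and $L$ denotes any quantity of the form $C\ell^C$.

\subsection{Properties of the viscous shock wave}
By scaling we take the upstream density and velocity equal to $1$, and $\mu=3/4$. We write $x$ for $x_1$, and from now on $\rho$, $U=1/\rho$ and $p$ denote the density, velocity and pressure of the profile. On Becker's profile $H$ is constant. With $c=(\gamma-1)/\gamma$ and $\beta=1-c/2$,
\begin{equation}\label{profile}
g:=-U'=\frac{\beta(1-U)(U-\eps)}{U},\qquad p=\frac{\beta\eps}U-\frac{cU}2,\qquad g+p+U=1+p_- .
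\end{equation}
Since $p_->0$, we have $\vartheta:=c/(2\eps)\in(0,1)$. With $b:=p+cU$,
\[
p'=b\rho g,\qquad g'=g-p',\qquad 0<p\le b\le2\eps\rho,\qquad \gamma p_+=1+\tfrac12(\gamma-1)(1-\eps).
\]
Let $z$ be the mass coordinate, $dz=\rho\,dx$, with $z=0$ where $U=1/2$. Then
\begin{equation}\label{decay}
\partial_zU\le-\tfrac13(U-\eps)\qquad\text{for }z\ge0 .
\end{equation}
We put the origin $x=0$ where $U=\eps+\eps^{m_0}$, with $m_0$ a large integer fixed in Lemma \ref{lem:star}. Its mass coordinate is $z_1\le C\ell$.

\subsection{The eigenvalue equations}
Let $\rho\sigma$, $(u,\mathbf w)$ and $h$ be the perturbations of the density, the velocity and $H$. Put $k=|\eta|$, $W=i\eta\cdot\mathbf w/k$ and $D=\la+U\partial_x$. The components of $\mathbf w$ orthogonal to $\eta$ solve $\rho D\mathbf w=\mu(\mathbf w''-k^2\mathbf w)$, and vanish by an energy estimate. With
\begin{gather*}
d=u'+kW,\qquad V=\mu(W'+ku),\qquad j=\rho u+\sigma,\qquad Y=Uj,\\
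\pp=p\sigma+c(\rho h-u)=b\sigma+\varpi,\qquad\varpi=c(\rho h-Y),\qquad P=\pp-d,
\end{gather*}
where $\pp$ is the pressure perturbation, the remaining equations are
\begin{equation}\label{ev}
\left\{\begin{aligned}
&D\sigma+d+\rho gu=0,\\
&\rho Du-gj+P'+kV=0,\\
&\rho DW-kP-V'=0,\\
&\rho Dh-h''+k^2h=\la\pp+\tfrac13kUV+kgW.
\end{aligned}\right.
\end{equation}
We also set
\[
\begin{gathered}
Q=u+P,\qquad\Pi=Q+Y,\qquad T=W-V,\qquad F=h-h',\\
s=U\sigma=Y-u,\qquad E=\Pi-2Y,\qquad J=kT-\la j.
\end{gathered}
\]
Then \eqref{ev} is a first-order system for $\X=(j,\Pi,T,F,s,W,h)$:
\begin{equation}\label{first}
\begin{gathered}
j'=-\la\rho\sigma-k\rho W,\qquad \Pi'=-\la j-k(W+V),\qquad T'=-\la\rho W+kP,\\
F'=-(\la\rho+k^2)h+\la\pp+\tfrac13kUV+kgW,\\
s'=P-\pp-gj-\la\sigma,\qquad W'=V/\mu-ku,\qquad h'=h-F.
\end{gathered}
\end{equation}
We call $j,\Pi,T,F$ the \emph{fluxes}; they are constant when $\la=k=0$. The system is real for real $\la,k$. It is invariant under a change of sign of $(k,W,T)$, so we call $W,T,V$ \emph{odd} and the other components \emph{even}. At $\la=k=0$ the \emph{translation mode} has $s=-g$, and all other components of $\X$ zero.

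\subsection{Constant states}
At a constant state, with $Z=h-UQ$, the equations give
\begin{equation}\label{const}
\begin{gathered}
\rho DV=\mu(V''-k^2V),\qquad\rho DZ=Z''-k^2Z,\\
E'=J+2\la\rho s,\qquad J'=k^2E+(k^2+\la^2\rho^2)s,\\
\gamma s'=E+s-\gamma(\la+p)\rho s-(\gamma-1)\rho Z.
\end{gathered}
\end{equation}
For the equation on $Z$, note that $\rho D-\partial_x^2+k^2$ maps both $h-Uu$ and $UP$ to $D\pp$. Thus the exponents $\nu$ of the solutions $e^{\nu x}$ are the roots of
\begin{equation}\label{roots}
\mu(\nu^2-k^2)=\Lambda,\qquad\nu^2-k^2=\Lambda,\qquad\gamma(\nu^2-k^2)(\Lambda+\rho p)=\Lambda^2,
\end{equation}
where $\Lambda=\rho\la+\nu$. If $\re\la\ge0$ and $(\la,k)\neq(0,0)$, no root is imaginary. Letting $\la\to+\infty$, we see that each equation has exactly one root with positive real part. So on this set the Evans function is defined, analytic in $\la$ and continuous in $k$, and its zeros are the eigenvalues \cite{Z}.

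Upstream, no root has $\frac14\le\re\nu\le\frac34$ if $\re\la\ge-\frac1{10}$. Indeed, each equation would give $\gamma(\re\nu)^2\ge\re\nu-\frac1{10}-p_-$, which is false for small $\eps$. Hence the solutions that are $O(e^{3x/4})$ at $-\infty$ form a three-dimensional space $S(\la,k)$, analytic in the parameters. It contains every eigenfunction with $\re\la\ge0$.

\subsection{Lagrangian variables}
For a solution in $S$, let the displacements $\xi,\zeta$ be the solutions of $(D+g)\xi=u$ and $D\zeta=W$ that are $O(e^{3x/4})$ at $-\infty$. Put $\theta=\xi'+k\zeta$. The first equation of \eqref{ev} says that $D(\sigma+\theta+\rho g\xi)=0$. Therefore
\begin{equation}\label{lag}
\begin{gathered}
s=-U\theta-g\xi,\qquad Y=\la\xi-kU\zeta,\qquad\pp=-b\theta-p'\xi+\varpi,\\
(D+b)\theta=\varpi-\Pi+2Y+U\theta .
\end{gathered}
\end{equation}
The \emph{data} of the solution are
\[
\psi=\xi(0),\qquad w=W(0),\qquad h_0=h(0),\qquad\N:=|\psi|+|w|+|h_0|.
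\]

\section{High frequencies}

\begin{proposition}\label{prop:high}
There exists $C_0$ such that, for small $\eps$, there is no eigenvalue with $\re\la\ge0$ and either $|\la|\ge C_0$ or $k\ge\eps^{-3/4}$.
\end{proposition}

\begin{proof}
\emph{Step 1: large $|\la|$.} In this step $\|f\|^2=\int_\bbr e^{-x}|f|^2dx$. Put $v=\la u/(\la+g)$, $\varsigma=\sigma+\rho gv/\la$ and $\mathbf v=(v,W)$. The first three equations of \eqref{ev} become
\begin{equation}\label{ale}
D\varsigma+v'+kW=0,\quad\rho\la v-g\varsigma+Q'+kV=0,\quad\rho\la W+V/\mu-kQ-V'=0,
\end{equation}
where $V=\mu(W'+k(1+g/\la)v)$ and
\[
Q=(1-c)v+p\varsigma+c\rho h-(1+g/\la)v'-kW,\qquad\la\pp=\la(p\varsigma+c\rho h-cv)-p'v .
\]
Let $\E^2=|\la|\|\sqrt\rho\,\mathbf v\|^2+\|\mathbf v'\|^2+k^2\|\mathbf v\|^2$. Testing the last two equations of \eqref{ale} with $e^{-x}\bar{\mathbf v}$ gives
\[
\la\|\sqrt\rho\,\mathbf v\|^2+\|v'+kW\|^2+\mu\|W'+kv\|^2=O\big(|\la|^{-1/2}\E^2+(\|\varsigma\|+\|h\|)\E\big).
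\]
Hence $\E\le C(\|\varsigma\|+\|h\|)$ for large $|\la|$.

Next we test the equation for $h$ with $e^{-x}\bar h$. We use $\sqrt U(p+c)\le C\sqrt\eps$ and $\int p'\le1$, and we bound $e^{-x}|v||h|$ by the Sobolev inequality. This gives
\[
|\la|^{1/2}\|\sqrt\rho\,h\|\le C\big(\sqrt{\eps|\la|}\,(\|\varsigma\|+\|v\|)+\E\big).
\]
Consequently
\[
\|h\|\le C(\sqrt\eps+|\la|^{-1/2})\|\varsigma\|,\qquad\E+\|Q\|+\|V\|\le C\|\varsigma\|.
\]
By \eqref{ale}, the norms of $(UQ)'+kUV$ and $(UV)'+kUQ$ are at most $C|\la|^{1/2}\|\varsigma\|$. Squaring, adding, and integrating the cross terms by parts, we get $\|UQ'\|\le C|\la|^{1/2}\|\varsigma\|$.

Finally, $f=\varsigma-Q/\la$ solves
\[
(D+p)f=-(1-c)v-c\rho h+(gv'-UQ'-pQ)/\la .
\]
Since $2p+g+U\ge1$, we have $\|f\|\le2\|(D+p)f\|$. Thus $\|\varsigma\|\le C(\sqrt\eps+|\la|^{-1/2})\|\varsigma\|$, and the solution vanishes if $|\la|\ge C_0$.

\emph{Step 2: $|\la|\le C_0$ and $k\ge\eps^{-3/4}$.} We use $L^1$ and $L^\infty$ norms on $\bbr$. Put
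\[
X=\|p\sigma\|_1,\qquad\mathcal Y=\|P\|_1+\|V\|_1+\|\pp-p\sigma\|_1,
\]
so that $\|d\|_1\le X+\mathcal Y$. Since $(u\pm W)'\pm k(u\pm W)=d\pm V/\mu$,
\[
\|u\|_\infty\le\tfrac12X+C\mathcal Y,\qquad k\|(u,W)\|_1+\|(u,W)'\|_1\le C(X+\mathcal Y).
\]
The mass equation implies
\begin{equation}\label{kato}
U|\sigma|'+p|\sigma|\le\Phi:=|P|+|\pp-p\sigma|+\rho g|u|,
\end{equation}
and so $\|g\sigma\|_1\le\mathcal Y+\ell\|u\|_\infty$. The momentum equations read
\[
(P\pm V)'\pm k(P\pm V)=-\rho Du+gj\pm\rho DW.
\]
Kato's inequality in the equation for $h$ gives $k^2\|h\|_1\le Ck(X+\mathcal Y)$. Together these yield $\mathcal Y\le C(R/k^2+\ell/k)(X+\mathcal Y)$, that is, $\mathcal Y=o(1)X$.

Solving \eqref{kato}, we find $X\le\int\phi\,\Phi\,dx$, where
\[
\phi(x)=\rho(x)\int_x^\infty p(y)\exp\Big(-\int_x^yp\rho\Big)dy .
\]
We have $\phi\le1$ because $\rho$ increases. The exponential equals $e^{-(1-c)(y-x)}g(y)/g(x)$, so also
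\[
\phi\le\frac1{Ug}\int_\eps^Up\,dU\le\frac{\eps\ln(U/\eps)}{(1-U)(U-\eps)} .
\]
We use the first bound near $U=1$, and elsewhere the second with $t=\eps/U$. By dominated convergence,
\[
\limsup_{\eps\to0}\int\phi\rho g\,dx=\limsup_{\eps\to0}\int_\eps^1\phi\,\frac{dU}U\le\int_0^1\frac{\ln(1/t)}{1-t}\,dt=\frac{\pi^2}6 .
\]
Hence $X\le(\pi^2/12+o(1))X$. So $X=0$, and the solution vanishes.
\end{proof}

\section{The pressureless problem}

In this section $\eps=c=p=b=0$, and the profile is $U=1-e^x$, $g=e^x$ on $x<0$. The first three equations of \eqref{ev} are closed, with $P=-d$. We shall see in the proof of Lemma \ref{lem:bounded} that solutions in $S$ grow at most logarithmically as $x\to0$ in the variables $\xi,W,h,\zeta,\theta,\Pi,T,F$. Moreover, $\xi,W,h$ tend to limits $\psi,w,h_0$, with error $O(|x||\ln|x||^3)$.

\begin{lemma}\label{lem:wall}
If $\re\la\ge0$ and $k\in\bbr$, the map $S\to\mathbb C^3$ given by $(\psi,w,h_0)$ is bijective.
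\end{lemma}

\begin{proof}
Suppose that the data vanish and $k\ge0$. By \eqref{lag}, $u$ and $W$ are $O(|x||\ln|x||^3)$, while $\sigma,P,V$ grow at most logarithmically. So no boundary terms occur below. Put
\[
\tilde u=e^{-x/2}u,\qquad\tilde W=e^{-x/2}W,\qquad A=\tilde u'+k\tilde W,\qquad B=\tilde W'+k\tilde u.
\]
Testing the momentum equations with $e^{-x}(\bar u,\bar W)$ gives, in $L^2(-\infty,0)$,
\[
\|A\|^2+\mu\|B\|^2+\tfrac14\|\tilde u\|^2+\tfrac5{16}\|\tilde W\|^2\le\int\rho|u|^2+\re\int\sigma\bar u .
\]
Testing the mass equation with $\bar\sigma$ gives $0\le-\frac12\int g|\sigma|^2-\re\int(d+\rho gu)\bar\sigma$. We add the two inequalities and complete the square in $\sigma$. Since $\re\int\rho u\bar u'=-\frac12\int\rho^2g|u|^2$, the right-hand side is at most
\[
\int\rho|u|^2+\frac12\int e^{-x}|d-u+\rho gu|^2=\tfrac12\|A-\tfrac12\tilde u\|^2+k\re\int\rho u\bar W .
\]
Now $\|A\|^2+\|B\|^2=\|\mathbf f'\|^2+k^2\|\mathbf f\|^2$ for $\mathbf f=(\tilde u,\tilde W)$, and $\rho g\le1/|x|$. Hence
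\[
\|\mathbf f'\|^2+(k^2+\tfrac14)\|\mathbf f\|^2\le k\int\Big(\frac1{|x|}+\frac12\Big)|\mathbf f|^2 .
\]
Expanding $\|\mathbf f'-(\frac1x+\frac k2)\mathbf f\|^2\ge0$ gives $k\int|\mathbf f|^2/|x|\le\|\mathbf f'\|^2+\frac{k^2}4\|\mathbf f\|^2$. As $3k^2-2k+1>0$, we get $\mathbf f=0$, and then $\sigma=0$. Testing the last equation of \eqref{ev} with $\bar h$ gives $h=0$.
\end{proof}

Now let $\la=0$. Denote by $r$ and $r_\mu$ the larger roots of $r^2-r=k^2$ and $\mu r_\mu^2-r_\mu=\mu k^2$. The solution with data $(0,0,1)$ is $h=e^{rx}$, and it has $F(0)=1-r$. At the wall we may write
\[
-T=t_1\psi+t_2w,\qquad-\Pi=n_1\psi+n_2w,
\]
with real coefficients. To first order at $k=0$, \eqref{first} gives
\begin{equation}\label{smallk}
T=-k\psi e^x,\qquad V=(k\psi+w)e^{x/\mu},\qquad W=V+T .
\end{equation}
Thus $(t_1,t_2,n_1,n_2)/k\to(1,0,0,\frac32)$ as $k\to0$.

\begin{lemma}\label{lem:signs}
For $k>0$ we have $0<t_1<k$, the numbers $t_2,n_1,n_2$ are positive, and
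\begin{equation}\label{steady}
(t_1+n_1)\big(\mu(r_\mu+k)+t_2\big)>t_1(t_2+n_2).
\end{equation}
\end{lemma}

\begin{proof}
Put $y=k/r_\mu$, $\alpha=k^2/r=r-1$, $\alpha_\mu=k^2/r_\mu$ and $\delta=\alpha-\alpha_\mu$. Then $r_\mu-r=\frac13-\delta$ and $0<\delta=\alpha(r_\mu-r)/r_\mu$. It follows that $\delta\le\alpha/(3+6\alpha)$, and so $\delta/r\le\frac1{15}$.

Define $\phi_1,\phi_2$ by $T'-rT=k\phi_1$ and $V'-r_\mu V=-k\phi_2$. Then \eqref{ev} gives
\begin{gather*}
\phi_1'+\alpha\phi_1=\phi_2'+\alpha_\mu\phi_2=gj,\qquad j'=-k\rho W,\\
W'-r_\mu W=-(r_\mu-r)T+k(\phi_1-\phi_2).
\end{gather*}
Since $T'=-kd$ and $\phi_2=Q+yV$, we have at the wall, with $T_0=T(0)$,
\begin{equation}\label{wallrel}
k\psi=-T_0-k^2\int W,\qquad-\Pi(0)=y(w-T_0)-\phi_2(0).
\end{equation}
If a weight $a\ge0$ is nondecreasing in $|x|$, Fubini's theorem gives
\[
\int a|gj|\le k\|W\|_1\int_{-\infty}^0a\,e^xdx,
\]
because $\rho(x)\int_x^0a\,e^{x'}dx'$ is a mean of $a$ over $[x,0]$. We apply this with $a=1$, with $a=\int_0^{|x|}e^{-\alpha t}dt$, and with $a=\int_0^{|x|}(e^{-\alpha_\mu t}-e^{-\alpha t})dt$, and obtain
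\[
|\phi_2(0)|\le k\|W\|_1,\qquad\|\phi_1\|_1\le\frac kr\|W\|_1,\qquad\|\phi_1-\phi_2\|_1\le\frac{k\delta\,\|W\|_1}{r(1+\alpha_\mu)}.
\]
Let $W^0=we^{r_\mu x}+T_0(e^{rx}-e^{r_\mu x})$. Integrating the equations for $T$ and $W$ backward from the wall, we get
\[
\|W-W^0\|_1\le\frac1{r_\mu}\Big((r_\mu-r)\frac kr\|\phi_1\|_1+k\|\phi_1-\phi_2\|_1\Big)\le\frac{2\delta}r\|W\|_1 .
\]
Hence $\|W-W^0\|_1\le\frac16\|W^0\|_1$. In particular, $(T_0,w)$ may be used to parametrize $(\sigma,u,W)$.

For $(T_0,w)=(-1,0)$ we have $W^0<0$ and $k\|W^0\|_1\le y/3$. So \eqref{wallrel} gives $\psi=:\psi_1>1/k$ and $-\Pi(0)=:\pi_1>0$.

For $(T_0,w)=(0,1)$ we have $W^0>0$ and $k\|W^0\|_1=y$. The contribution of $W^0$ to $\phi_2(0)$ lies in $[-y,0]$. So $\psi=:\psi_2<0$ and $-\Pi(0)=:\pi_2\in[\frac56y,\frac{13}6y]$.

Now $t_1=1/\psi_1$, $t_2=-\psi_2/\psi_1$, $n_1=\pi_1t_1$ and $n_2=\pi_2+\pi_1t_2$, which gives the signs. Since $\mu(r_\mu+k)=1/(1-y)$, inequality \eqref{steady} is equivalent to $1+\pi_1>(1-y)\pi_2$. This holds because $\frac{13}6y(1-y)<1$.
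\end{proof}

\section{Reduction to algebraic relations}

We return to $\eps>0$, and put $\mathcal D=\{|\la|\le C_0+1,\ \re\la\ge-1/\ell\}$.

\subsection{Upstream estimates}

\begin{lemma}\label{lem:bounded}
Fix $k_1>0$. For small $\eps$, $\la\in\mathcal D$, and $k$ in a fixed complex neighborhood of $[-k_1,k_1]$, a solution in $S$ is determined analytically by its data. The functions $\xi,W,h,\zeta,\theta,\Pi,T,F$ are bounded by $C\N e^{x/2}$ for $z\le0$, and by $C\N(1+z)^2$ for $0\le z\le z_1$.

At $\la=0$, consider the values of $\Pi,T,F$ at $x=0$ and the integrals of $W,V,UV,gW,h$ over $x<0$, as linear functions of the data. As $\eps\to0$, they converge uniformly in $k$ to those of Section 4.
\end{lemma}

\begin{proof}
On $z\le0$ the coefficients depend smoothly on $(\eps,c)$ up to $(0,0)$, and they converge uniformly exponentially at $-\infty$. By the gap in the upstream exponents, $S$ has local analytic bases that converge as $\eps\to0$.

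On $z\ge0$, by \eqref{first} and \eqref{lag}, the vector $\mathbf Y$ of the eight functions solves $\partial_z\mathbf Y=(A_0+UA_1)\mathbf Y$. Here $A_1$ is bounded, and $A_0$ is the triangular system
\begin{gather*}
\partial_z\xi=\partial_zW=\partial_zh=0,\qquad\partial_z\zeta=W-\la\zeta,\qquad\partial_z\Pi=-\la^2\xi,\qquad\partial_zT=-\la W,\\
\partial_zF=-\la(h+bg\xi),\qquad\partial_z\theta=-(\la+b)\theta+c\rho h-\Pi+2\la\xi .
\end{gather*}
For $\la\in\mathcal D$ and $0\le z'\le z\le z_1$, its propagator is $O((1+z-z')^2)$. By \eqref{decay}, $\int_0^{z_1}U(1+z)^2dz\le C$. So Gronwall's inequality gives $|\mathbf Y|\le C(1+z)^2|\mathbf Y|_{z=0}$. The same holds on $z\ge0$ for $\eps=0$ and $\re\la\ge0$.

The $z$-derivatives of $\xi,W,h$ are $O(U(1+z)^2)$. So are those of $\Pi,T,F$ when $\la=0$. Hence the data, and the other quantities in the statement, converge along a basis by dominated convergence. Lemma \ref{lem:wall} and compactness show that the data map has a uniformly bounded inverse.
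\end{proof}

For large $k$ we have the following estimate, which is proved in the Appendix.

\begin{lemma}\label{lem:large}
There exists $k_1$ such that, for small $\eps$, $\la\in\mathcal D$ and $k_1\le k\le\eps^{-3/4}$, a solution in $S$ is determined by its data. At $x=0$ it satisfies $|\zeta|+|\theta|/k\le L\N$ and
\[
(T,\Pi,F)=-k\,(f,f,h_0)+O(1+|\la|\ell+\eps\ell^3k^2)\N,\qquad f=\tfrac67\big((\la+1)\psi+w\big).
\]
\end{lemma}

\subsection{Downstream relations}
We first remove the tail of the profile in a way that keeps the analytic and real structure.

\begin{lemma}\label{lem:star}
If $m_0$ is large enough, then for $(\la,k)$ as in Lemma \ref{lem:bounded} or \ref{lem:large} there is a linear map $S\ni\X\mapsto\X^*\in\mathbb C^7$ with the following properties.
\begin{enumerate}
\item It is analytic in the parameters, real for real parameters, and respects parity. Moreover $|\X^*-\X(0)|\le\eps^{10}\N$.
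\item At $\la=k=0$ the fluxes of $\X^*$ vanish, and $\X^*=\X(0)$ for the translation mode.
\item If $\re\la\ge0$, $k$ is real, $(\la,k)\ne(0,0)$, and $\X$ is an eigenfunction, then $\X^*$ is the initial value of a decaying solution at the constant downstream state.
\end{enumerate}
\end{lemma}

\begin{proof}
With $z$ now measured from $x=0$, write \eqref{first} as $\partial_z\X=(A_++B)\X$, where $A_+$ is the limit matrix. We have $|A_+|\le R^C$ and $|B|\le R^C\eps^{m_0}e^{-z/3}$, with exponents independent of $m_0$. By \eqref{roots}, six eigenvalues of $A_+$ are $o(1)$ and the seventh is $-1-\la+o(1)$. Let $\mathbb P$ be the spectral projection for the six.

Dunford integrals and Cramer's rule give $|e^{A_+z}|+|e^{-A_+z}\mathbb P|\le R^Ce^{z/10}$. For large $m_0$, Gronwall's inequality then gives $|\X|\le R^Ce^{z/10}\N$. Put
\[
\X^*=\X(0)+\int_0^\infty e^{-A_+z}\,\mathbb PB\X\,dz .
\]
Then (1) holds for large $m_0$. At $\la=k=0$ the flux rows of $A_+$ and $B$ vanish. The $s$-axis is then invariant under both, and it is the kernel of $\mathbb P$. This gives (2). Duhamel's formula shows that the unstable projection of $\X^*$ vanishes if $\X$ decays, which is (3).
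\end{proof}

From now on, a symbol such as $T$, $Y$ or $E$ denotes the value computed from $\X^*$ at the constant downstream state, unless it is under an integral or evaluated at $x=0$. We also take $w=W^*$ and $h_0=h^*$ as data. By (1) and (2), this change does not affect the preceding lemmas.

Let $\la=i\tau$ with $0\le\tau\le C_0$, and let $0\le k\le\eps^{-3/4}$. By Cauchy's estimates on discs of radius $1/\ell$, the three lemmas and \eqref{lag} give
\begin{equation}\label{up}
\begin{gathered}
\begin{aligned}
-(T,\Pi,F)={}&(t_1,n_1,f_1)\psi+(t_2,n_2,f_2)w+(t_3,n_3,f_3)h_0\\
&+O(\tau(L+k))\N,
\end{aligned}\\
Y=\la\psi+O(\eps L(k+\tau))\N,\qquad|s|\le\eps L(1+k)\N .
\end{gathered}
\end{equation}
The coefficients now depend on $\eps$. They are real, independent of $\tau$, and $O(k)$.

Suppose that $\eps\to0$ and $0<k\to k_\infty\in[0,\infty]$, and write $\hat t_1=\lim t_1/k$, and so on. Then $\hat t_3=\hat n_3=0$ and $\hat f_3\ge0$. The vector $(\hat t_1,\hat t_2,\hat n_1,\hat n_2)$ is $(1,0,0,\frac32)$ if $k_\infty=0$, and $\frac67(1,1,1,1)$ if $k_\infty=\infty$. Otherwise it is given by Lemma \ref{lem:signs}.

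Now let $\X$ be an eigenfunction. Let $\nu_1,\nu_2,\kappa$ be the downstream roots with positive real part of the three equations \eqref{roots}. Put
\[
\Lambda=R\la+\kappa,\qquad c_2=\kappa^2-k^2=\frac{\eps\Lambda^2}{\gamma(p_++\eps\Lambda)},\qquad c_3=\frac{c\Lambda}{p_++c\eps\Lambda}.
\]
For the decaying solution of \eqref{const} we have $V'=(1/\mu-\nu_1)V$ and $Z'=(1-\nu_2)Z$. Furthermore, $\Phi=J+\kappa E+\gamma c_2s$ solves $\Phi'=\kappa\Phi-(\gamma-1)Rc_2Z$. We integrate this equation, and use $(\kappa+\nu_2-1)(\nu_2-\kappa)=\Lambda-c_2$. This gives the three exact relations
\begin{align}
&J+\kappa E+\mathcal S=0,\qquad\mathcal S:=\gamma c_2s-c_3(1-\kappa/\nu_2)G,\tag{A}\\
&\mu(\nu_1^2-k^2)w=\nu_1T+kQ,\tag{B}\\
&\nu_2(h_0-\eps Q)=G,\tag{C}
\end{align}
where $G:=Z-Z'=F-\eps Q-\la u-\eps kV$ and $J=kT-R\la Y$. Eliminating $E$ between (A) and (B) gives
\begin{equation}\tag{B$'$}
\mu(\nu_1^2-k^2)w=\Big(\nu_1-\frac{k^2}\kappa\Big)T+k\Big(1+\frac{R\la}\kappa\Big)Y-\frac k\kappa\mathcal S .
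\end{equation}

The following facts follow from \eqref{roots} and \eqref{up}. We have $\mu(\nu_1^2-k^2)=R\la+\nu_1$, $\re\nu_1\ge r_\mu$ and $0\le\arg\nu_i\le\pi/4$. Moreover,
\begin{equation}\label{sizes}
\begin{gathered}
|\nu_i|\sim1+k+\sqrt{R\tau},\qquad|\nu_1-k|\sim1+R\tau/|\nu_1|,\qquad|\kappa|\le C(k+\sqrt R\,\tau),\\
|c_2|\le C(R\tau^2+\eps k^2),\qquad|c_3|\le C(\tau+\eps k),\\
|T|+|\Pi|+|Q|+|G|\le C(k+L\tau)\N .
\end{gathered}
\end{equation}

\section{Proof of Theorems \ref{thm:spectral} and \ref{thm:nonlinear}}

\begin{proposition}\label{prop:axis}
For small $\eps$ there is no eigenvalue $\la=i\tau$ with $|\tau|\le C_0$, $0\le k\le\eps^{-3/4}$ and $(\tau,k)\ne(0,0)$.
\end{proposition}

Suppose that there are eigenfunctions along a sequence $\eps\to0$. By conjugation we may assume $\tau\ge0$. After passing to a subsequence, $\tau$, $k$, $\vartheta$ and $\omega:=\sqrt R\,\tau/k$ have limits in $[0,\infty]$, as do the other ratios used below. We reach a contradiction in each of five cases.

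\subsection{Non-glancing frequencies}

\emph{Case 1: $\omega\to\infty$.} This includes $k=0$. Here $|\nu_i|\gg k+L\tau$, so (B), (C) and \eqref{sizes} give $w,h_0=o(\N)$. Relation (A) gives
\[
R\tau^2|\psi|\le C\sqrt R\,\tau(k+L\tau)\N+o(R\tau^2)\N .
\]
Hence $\psi=o(\N)$, a contradiction.

In the other cases $\tau\le C\sqrt\eps\,k$. Then
\begin{equation}\label{Sh}
|\mathcal S|\le Lk(\tau+\eps k)\N,\qquad|h_0|\le\frac{Ck}{|\nu_1|}\big(|\psi|+|w|\big).
\end{equation}
The second bound follows from (C). If $\tau\to0$, then (C) reads $(\nu_2+f_3)h_0=O(k)(|\psi|+|w|)+o(k)\N$, and $\hat f_3\ge0$. Otherwise $k\to\infty$, and Lemma \ref{lem:large} gives the same relation with $k$ in place of $f_3$.

\emph{Case 2: $\omega$ is bounded and $\tau$ has a positive limit.} Normalize $\N=1$ and pass to the limit, so that $(\psi,w)\ne0$. Let $\chi=\lim R\la/k^2\in i[0,\infty)$. Then $\nu_1/k\to\hat\nu$ and $\kappa/k\to\hat\kappa$, where $\hat\kappa^2=1+\chi\la/(1+\la)$. Thus $\re\hat\nu>0$, and $\hat\kappa$ lies in the closed first quadrant. By Lemma \ref{lem:large}, (A) and (B) become
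\[
\chi\la\psi=-(1+\hat\kappa)f,\qquad\chi w=-(1+\hat\nu)f,\qquad f=\tfrac67((\la+1)\psi+w).
\]
If $\chi\neq0$, then $f\ne0$, and therefore
\[
\tfrac76\chi+2+\hat\nu+\hat\kappa+(1+\hat\kappa)/\la=0.
\]
This is impossible, as the real part is at least $2$.

If $\chi=0$, then $f=0$, so $T=o(k)$. We divide (B$'$) by $R\la$ and use $|\nu_1-k^2/\kappa|\le C(1+R/k)$. This gives $w=\la\psi$. Then $(2\la+1)\psi=0$, so $\psi=w=0$, a contradiction.

In the remaining cases $\tau\to0$, and the error in the first relation of \eqref{up} is $o(k)\N$.

\emph{Case 3: $\tau\to0$ and $\omega\to0$.} Here $\kappa/k\to1$, and (A) divided by $k$ gives
\[
(t_1+n_1)\psi+(t_2+n_2)w=o(k)\N .
\]
Next we divide (B$'$) by $\nu_1-k$. Observe that $\tau|\nu_1|/k\to0$ and $\eps L|\nu_1|\to0$. By \eqref{sizes} and \eqref{Sh}, the coefficient of $T$ becomes $1+o(1)$, and the last two terms become $o(k)\N$. Thus
\[
t_1\psi+\big(\mu(\nu_1+k)+t_2\big)w=o(k)\N .
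\]
After eliminating $w$, the coefficient of $\psi$ has modulus at least
\[
t_1+n_1-\frac{t_1(t_2+n_2)}{\mu(r_\mu+k)+t_2}\ge\frac kC .
\]
For $0<k_\infty<\infty$ this is \eqref{steady}, and for $k_\infty=0$ or $\infty$ it follows from the explicit limits. Hence $\psi$, $w$ and $h_0$ are $o(\N)$, a contradiction.

It remains to consider $\tau\to0$ and $\omega\to\omega_\infty\in(0,\infty)$. Then $|\nu_1|\gg k$. By (B) and \eqref{Sh}, we may normalize $\psi=1$, and
\begin{equation}\label{w}
w=-\frac{t_1}{\mu\nu_1}(1+o(1)),\qquad h_0=O(k/|\nu_1|).
\end{equation}
Relation (A) becomes
\begin{equation}\label{disp}
R\tau^2=kt_1+\kappa n_1+(kt_2+\kappa n_2)w+o(k^3/|\nu_1|)+O(k\tau(L+k)).
\end{equation}
Hence $\omega_\infty^2=\hat t_1+\hat\kappa\hat n_1$, where $\hat\kappa=\lim\kappa/k$ satisfies $\hat\kappa^2=1-\omega_\infty^2$.

\emph{Case 4: in addition $k_\infty>0$.} If $\hat\kappa$ were imaginary or zero, we would have $1\le\omega_\infty^2=\hat t_1<1$. So $\hat\kappa>0$. Since $c_2=-R\tau^2(1+O(\tau))$, it follows that $\im\kappa=O(k\tau)$.

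We take the imaginary part of \eqref{disp}. Since $\arg\nu_1\to\pi/4$ and $\hat t_2+\hat\kappa\hat n_2>0$, the term containing $w$ contributes at least $k^3/(C|\nu_1|)\sim k^2\sqrt\tau$. All other terms contribute $o(k^2\sqrt\tau)$, because $\tau\to0$ and $L\sqrt\tau/k\le L\eps^{1/4}$. This is a contradiction.

\subsection{Glancing frequencies}

\emph{Case 5: in addition $k\to0$.} Now $\omega_\infty=1$ and $\kappa=o(k)$, and we must expand to the next order. Put $q=1/\nu_1$ and $\varrho=\tau+k^2$. Then
\[
\re q>0,\qquad\im q\le0,\qquad|q|\ge\eps^{1/4},\qquad w=-\tfrac43kq(1+o(1)).
\]
We write $o_r$ for error terms that are \emph{real}.

\emph{Step 1: Taylor expansions.} The even quantities $G$ and $Q$ vanish at $\la=k=0$. So parity, Cauchy's estimates and (C) give $h_0=O(L\varrho)$.

Consider any linear function of the data whose coefficients are analytic, real for real parameters, and bounded by $\mathsf M$. By parity and Cauchy's estimates, it has the following form.
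\begin{itemize}
\item If it is even, it equals its real value on the translation mode, up to $O(\mathsf ML\varrho)$. If it is odd, it is $O(\mathsf Mk)$.
\item Suppose that it vanishes identically at $\la=k=0$. Then it is $a\la+O(\mathsf MLk^2)$ if even, and $ak+O(\mathsf MLk\varrho)$ if odd, with $a=O(\mathsf ML)$ real.
\end{itemize}

Integrating \eqref{first} over $x<0$ and using \eqref{lag}, we obtain
\begin{align*}
J(0)&=k^2\!\int P+\la^2\!\int\rho\sigma=k^2\!\int P-\la^2\Big(\rho(0)\psi+k\!\int\rho\zeta\Big),\\
\int P&=-(1+\la)\psi-k\int W+\mathcal R,\\
\Pi(0)&=-k\int(W+V)-\la\int(\la\rho\xi-k\zeta),\\
F(0)&=k\int(\tfrac13UV+gW)+\la\int\pp-\int(\la\rho+k^2)h,
\end{align*}
where
\[
\mathcal R=\int(p\xi'-b\theta+\varpi)+(U(0)-p_-)\psi-U(0)\xi'(0).
\]
By Lemma \ref{lem:bounded}, $|\mathcal R|\le\eps L\N$. On the translation mode, $\xi$ is a multiple of $1-U$ and $\int P=-\psi$, so $\mathcal R$ vanishes there. Thus $\mathcal R=O(\eps L\varrho)$. In the same way,
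\[
\int\pp=-1+o_r(1)+O(L\varrho),\qquad\int\rho h=O(L\varrho),\qquad Y(0)=\la+O(\eps Lk^2).
\]
Also $\int h=o(1)$, by its convergence at $\la=0$.

The integrals of the odd functions differ from their values at $\la=0$ by $O(L\tau k)=o(kq)$. By Lemma \ref{lem:bounded}, \eqref{smallk} and \eqref{w}, up to errors $o_r(k)+o(kq)$,
\begin{gather*}
\int W=-k(\tfrac14+q),\qquad\int(W+V)=k(\tfrac12-2q),\\
\int(\tfrac13UV+gW)=-k\,a(q),\qquad a(q):=\tfrac57q-\tfrac1{28}.
\end{gather*}
Finally, we apply the two rules above to $\X^*-\X(0)$, with $\mathsf M=\eps^{10}$. The result is
\begin{equation}\label{exp}
\begin{aligned}
J&=-(k^2+R\la^2)-\la k^2+k^4(\tfrac14+q)+o_r(k^4+\eps k^2)+o(k^2\tau+k^4|q|),\\
E&=-2\la(1+o_r(1))-k^2(\tfrac12-2q)+o_r(k^2)+o(k^2q),\\
G&=-\la(1+o_r(1))-k^2a(q)+o(k^2),\\
s&=o_r(\eps)+O(\eps L\varrho).
\end{aligned}
\end{equation}

\emph{Step 2: the rescaled relations.} Put
\[
K=R\tau,\qquad m=\kappa/\tau,\qquad\Delta=(k^2+R\la^2)/\tau^2\in\bbr .
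\]
Then $\re m>0$, $\sqrt\eps\,m\to0$, and $k^2/\tau=K(1+o_r(1))$. Dividing the formula for $c_2$ by $\tau^2$ gives
\begin{equation}\label{G1}
\Delta=m^2-\frac{2im+\eps m^2}{\gamma p_+}-\vartheta+o_r(1)-iK(1+o(1)).
\end{equation}
Its imaginary part shows that
\begin{equation}\label{imm}
\im m=1+o(1)+\frac{K}{2\re m}(1+o(1)).
\end{equation}
We next insert \eqref{exp} into (A), and use
\[
c_3(1-\kappa/\nu_2)=\frac{2\vartheta\tau}{p_+}(i+\eps m)\big(1+O(\tau|m|+\eps\tau)\big).
\]
This gives
\begin{equation}\label{G2}
\Delta=-iK+K^2(\tfrac14+q)-m\big(2i+K(\tfrac12-2q)\big)-2\vartheta+2i\vartheta Ka(q)+\mathsf e,
\end{equation}
where $\mathsf e=o(1+K^2+|m|^2)$. Comparing with \eqref{G1}, we get $|m|\le C(1+K)$ and
\begin{equation}\label{G3}
m^2+mK(\tfrac12-2q)=K^2(\tfrac14+q)-\vartheta+2i\vartheta Ka(q)+o(1+K^2).
\end{equation}
Keeping track of the real errors in \eqref{exp}, we also have
\begin{equation}\label{ime}
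\im\mathsf e=o\big(\re m+K+K^2|q|+K|\im m|\big).
\end{equation}
Here we used $\im c_2=2\tau^2\re m\,\im m$ and $L\varrho=o(K+K^2|q|)$.

\emph{Step 3: $K\to0$.} By \eqref{G3}, $|m|\le1+o(1)$. The imaginary part of \eqref{G2} and \eqref{ime} give $\re m=O(K)$. Then \eqref{imm} gives $\im m\ge1+1/C$, a contradiction.

\emph{Step 4: $K\to\infty$.} Here $q\to0$, $\arg q\to-\pi/4$ and $K|q|\to\infty$. By \eqref{G3}, $m/K$ tends to the positive root $\hat m$ of $\hat m^2+\hat m/2=1/4$. So $\im m=O(1)$ by \eqref{imm}. The imaginary part of \eqref{G2} now reads
\[
K^2(1+2\hat m)\im q=o(K^2|q|),
\]
which is impossible.

\emph{Step 5: $K$ has a finite positive limit.} We pass to the limit. Then $\im m\ge1$ by \eqref{imm}, and $n:=m+K(\frac14-q)$ satisfies
\[
n^2=K^2\big((q+\tfrac14)^2+\tfrac14\big)-\vartheta+2i\vartheta Ka(q),\qquad0\le\vartheta\le1 .
\]
Write $q+\frac14=q_1-iq_2$, with $q_1\ge\frac14$ and $q_2\ge0$. Then $\im n\ge1+Kq_2$, and
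\[
(\re n)^2=\re(n^2)+(\im n)^2\ge K^2(q_1^2+\tfrac14)+1-\vartheta>K^2q_1^2 .
\]
Hence $|\im(n^2)|>2Kq_1(1+Kq_2)$. On the other hand, $|\re a(q)|\le q_1$, so
\[
|\im(n^2)|=|-2K^2q_1q_2+2\vartheta K\re a(q)|\le2Kq_1(1+Kq_2).
\]
This contradiction completes the proof of Proposition \ref{prop:axis}.\qed

\subsection{Proof of Theorem \ref{thm:spectral}}
Fix a small $\eps$. By Propositions \ref{prop:high} and \ref{prop:axis}, for $k>0$ the Evans function has no zero on the boundary of the half-disc $\{\re\la\ge0,\ |\la|\le C_0\}$. So the number of its zeros inside does not depend on $k>0$. This number is zero for $k=\eps^{-3/4}$.

For $k=0$, a zero with $\re\la>0$ would persist for small $k>0$. Nonzero imaginary zeros are excluded by the two propositions. This proves the first assertion.

The uniform Evans condition requires in addition that the Evans function vanish to exactly first order at $(\la,\eta)=0$, in every direction with $\re\la\ge0$. By \cite{ZS,Z}, this is equivalent to transversality of the profile together with the uniform Lopatinski condition for the inviscid shock. The profile is transversal because the upstream state is a source of the profile equations \cite{Gi}. The Lopatinski condition holds for all ideal-gas shocks \cite{Er,Ma}.\qed

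\subsection{Proof of Theorem \ref{thm:nonlinear}}
We use the theorem of Zumbrun \cite{Z}, in the form stated in \cite[Section 1]{Ng}. It concerns Lax shocks in dimension $N\ge2$ for symmetrizable hyperbolic--parabolic systems satisfying hypotheses (A1)--(A3) and (H0)--(H5) of \cite{Ng}. If the uniform Evans condition holds, then for $n\ge[(N-1)/2]+4$ the shock is stable under small $L^1\cap H^n$ perturbations, with the rates stated in Theorem \ref{thm:nonlinear}.

As recorded in \cite{Z,Ng}, these hypotheses hold for shocks of ideal gas dynamics, with (H5) following from rotational invariance. The Evans condition is Theorem \ref{thm:spectral}.\qed

\appendix
\section{Proof of Lemma \ref{lem:large}}

We work on $x\le0$, with $\|f\|=\sup e^{-kx/2}|f(x)|$. This norm is finite on $S$, since the three upstream exponents are $k+O(1)$. Put
\[
\hat u=u+p\xi,\qquad\A=\|\hat u\|+\|W\|+\|h\|,\qquad\delta=1/k+\eps\ell^3k.
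\]
The number $\delta$ is small when $k_1$ is large and $\eps$ is small.

By \eqref{decay}, $|x|\le3U+C\eps\ell$ for $z\ge0$. Also $U\le|x|+2\eps$. Hence $\rho\le Ck$ for $x\le-1/k$. Let $I(x)=\int_{-1/k}^x\rho$ for $x\ge-1/k$, and $I=0$ otherwise. Then
\[
I\le C\ell,\qquad UI\le1/k,\qquad\int I=\int_{-1/k}^0|x|\rho\le C/k .
\]

\emph{Step 1: transported quantities.} Since $(D+1+p_--U)\xi=\hat u$, we have $\|\xi\|\le2\A$. For $\la\in\mathcal D$ and any coefficient $a\ge0$, the decaying solution of $(D+a)f=\Phi$ satisfies
\begin{equation}\label{transport}
|f|\le C\min(\ell,\rho/k)\,\|\Phi\|\,e^{kx/2}.
\end{equation}
With \eqref{lag}, this gives $\|\zeta\|\le C\ell\A$ and
\[
\|Y\|+\|u\|+\|U\theta\|+\|\varpi\|+\|U\pp\|\le C\A .
\]

\emph{Step 2: fluxes.} By \eqref{first},
\[
(\Pi\pm T)'\mp k(\Pi\pm T)=O(k+|\la|\rho)\A e^{kx/2}.
\]
We integrate the equation for $\Pi-T$ from $-\infty$, and the one for $\Pi+T$ from $-1/k$. For some constant $f_*$ we obtain
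\begin{equation}\label{PiT}
|\Pi+kf_*e^{kx}|+|T+kf_*e^{kx}|\le C(1+|\la|I)\A e^{kx/2}.
\end{equation}
Put $\A'=\A+|f_*|$. Then $\|UV\|\le C\A'$, and therefore
\[
(F\mp kh)'\mp k(F\mp kh)=O(k+|\la|\rho)\A'e^{kx/2}.
\]
In the same way as before, for some constant $h_*$,
\begin{equation}\label{Fh}
|F+kh_*e^{kx}|\le C(1+|\la|I)\A'e^{kx/2}.
\end{equation}
Integrating $h'=h-F$ gives $\|h-h_*e^{kx}\|\le C\A'/k$. By \eqref{lag}, \eqref{transport} and \eqref{PiT}, we also have $\|\theta\|+\|\xi'\|\le C\ell^2k\A'$.

\emph{Step 3: velocities.} From the definitions,
\[
(\hat u\pm W)'\pm k(\hat u\pm W)=-\Pi\mp T/\mu+u+Y+\varpi-b\theta+p\xi'\pm(W/\mu+kp\xi).
\]
Recall that $p\le b\le2\eps\rho$ and $\int_{z\ge0}\rho\,dx\le C\ell$. Integrating the upper equation from $-\infty$, and using \eqref{PiT} and $\frac12(1+1/\mu)=\frac76$, we get
\[
\|\hat u+W-\tfrac76f_*e^{kx}\|\le C\delta\A'.
\]
Integrating the lower equation from $0$ gives
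\[
\|\hat u-W\|\le|\hat u(0)-w|+C|f_*|+C\delta\A'.
\]
Finally, $\hat u(0)=(\la+1)\psi+O(\delta)\A'$.

For small $\delta$, these estimates give $\A'\le C\N$, so the data determine the solution. They also give
\[
f_*=\tfrac67((\la+1)\psi+w)+O(\delta)\N,\qquad h_*=h_0+O(1/k)\N .
\]
Evaluating \eqref{PiT} and \eqref{Fh} at $x=0$ completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{Be} R. Becker, Stosswelle und Detonation, Z. Phys. 8 (1922), 321--362.
\bibitem{Er} J. J. Erpenbeck, Stability of step shocks, Phys. Fluids 5 (1962), 1181--1187.
\bibitem{FS} H. Freist\"uhler and P. Szmolyan, Spectral stability of small-amplitude viscous shock waves in several space dimensions, Arch. Ration. Mech. Anal. 195 (2010), 353--373.
\bibitem{Gi} D. Gilbarg, The existence and limit behavior of the one-dimensional shock layer, Amer. J. Math. 73 (1951), 256--274.
\bibitem{Go} J. Goodman, Stability of viscous scalar shock fronts in several dimensions, Trans. Amer. Math. Soc. 311 (1989), 683--695.
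\bibitem{HoZ} D. Hoff and K. Zumbrun, Asymptotic behavior of multidimensional scalar viscous shock fronts, Indiana Univ. Math. J. 49 (2000), 427--474.
\bibitem{HX} F. Huang and L. Xu, Nonlinear stability of planar shock waves for the Navier--Stokes--Fourier equations in $\bbr^3$, arXiv:2611.11383.
\bibitem{Hu} J. Humpherys, Spectral stability for strong ideal-gas shock layers, arXiv:2610.22660.
\bibitem{HLaZ} J. Humpherys, O. Lafitte and K. Zumbrun, Stability of isentropic Navier--Stokes shocks in the high-Mach number limit, Comm. Math. Phys. 293 (2010), 1--36.
\bibitem{HLZ1} J. Humpherys, G. Lyng and K. Zumbrun, Spectral stability of ideal-gas shock layers, Arch. Ration. Mech. Anal. 194 (2009), 1029--1079.
\bibitem{HLZ2} J. Humpherys, G. Lyng and K. Zumbrun, Multidimensional stability of large-amplitude Navier--Stokes shocks, Arch. Ration. Mech. Anal. 226 (2017), 923--973.
\bibitem{KVW} M.-J. Kang, A. F. Vasseur and Y. Wang, $L^2$-contraction of large planar shock waves for multi-dimensional scalar viscous conservation laws, arXiv:1609.01825.
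\bibitem{Ma} A. Majda, The stability of multi-dimensional shock fronts, Mem. Amer. Math. Soc. 275 (1983).
\bibitem{MZ} G. M\'etivier and K. Zumbrun, Large viscous boundary layers for noncharacteristic nonlinear hyperbolic problems, Mem. Amer. Math. Soc. 826 (2005).
\bibitem{Ng} T. Nguyen, Stability of multi-dimensional viscous shocks for symmetric systems with variable multiplicities, Duke Math. J. 150 (2009), 577--614.
\bibitem{VY} A. F. Vasseur and L. Yao, Nonlinear stability of viscous shock wave to one-dimensional compressible isentropic Navier--Stokes equations with density dependent viscous coefficient, Commun. Math. Sci. 14 (2016), 2215--2228.
\bibitem{WW} T. Wang and Y. Wang, Nonlinear stability of planar viscous shock wave to three-dimensional compressible Navier--Stokes equations, J. Eur. Math. Soc., DOI 10.4171/JEMS/1486.
\bibitem{Z} K. Zumbrun, Stability of large-amplitude shock waves of compressible Navier--Stokes equations, Handbook of Mathematical Fluid Dynamics III, North-Holland, 2004, 311--533.
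\bibitem{ZS} K. Zumbrun and D. Serre, Viscous and inviscid stability of multidimensional planar shock fronts, Indiana Univ. Math. J. 48 (1999), 937--992.
\end{thebibliography}

\end{document}
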